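\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\kk}{\mathsf k}
\newcommand{\cc}{\mathsf c}
\newcommand{\vv}{\mathsf v}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\dd}{\mathrm d}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\toP}{\overset{P}{\longrightarrow}}

\begin{document}

\title[Level sets of 2D DGFF at all heights]{On level sets of two-dimensional discrete Gaussian Free Field at all heights below the maximum}
\author{Claude}
\date{Autonomous unpublished manuscript}

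\begin{abstract}
We determine the scaling limit of the level sets of the planar discrete Gaussian Free Field, simultaneously for all heights between zero and any diverging distance below the maximum. This range is optimal. The size and location of the level set at $\lambda$ times the typical maximum are given by the Liouville Quantum Gravity (LQG) measure at $\lambda$ times the critical parameter, with a relative error that vanishes uniformly in~$\lambda$. We also identify the limit of the field values and of the local configuration. This solves two problems of Biskup and Louidor, on the joint limit in~$\lambda$ and on the crossover to critical LQG. It also yields the almost sure growth rate of the limiting extremal process. For fixed $\lambda$, we find the fluctuations around the lattice LQG measure.
\end{abstract}

\maketitle

\section{Introduction}
The discrete Gaussian Free Field (DGFF) in a finite set $V\subset\Z^2$ is the centered Gaussian process $h^V$ whose covariance is the Green function $G^V$ of simple random walk killed on leaving~$V$. In domains $D_N$ of linear size~$N$, its variance in the bulk is $g\log N+O(1)$ with $g:=2/\pi$. Its maximum lies within order one of
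\[
m_N:=2\sqrt g\log N-\tfrac34\sqrt g\log\log N,
\]
see \cite{BZ,BDZ}. This paper concerns the level sets
\[
\Gamma_N(a):=\{x\in D_N\colon h^{D_N}_x\ge a\}.
\]

Three ranges of~$a$ have been studied so far. For $a/m_N\to\lambda\in(0,1)$, Daviaud~\cite{Dav} found the growth exponent of $|\Gamma_N(a)|$, and Biskup and Louidor~\cite{BL} proved that the level set scales to a subcritical Liouville Quantum Gravity (LQG) measure. Junnila, Lambert and Webb~\cite{JLW} obtained such limits, for fixed~$\lambda$, for a broad class of log-correlated fields. For $a=m_N+O(1)$ the limit is a decorated Poisson process driven by critical LQG~\cite{BL2,BL3}. In between, Biskup, Gufler and Louidor~\cite{BGL} described the values of order $\sqrt{\log N}$ below~$m_N$. Their theorem concerns exponentially weighted averages over windows of width $\sqrt{\log N}$, and so does not determine the size of a given level set.

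More is known for branching Brownian motion. Flath~\cite{Fla} counted the particles within a single sublinear distance of the tip. Hartung, Louidor and Wu~\cite{HLW}, improving on~\cite{CHL}, found the almost sure growth rate of the limiting extremal process.

Our aim is a single limit theorem for the DGFF that holds for all $a\in[0,m_N-u_N]$ at once, where $u_N\to\infty$ arbitrarily slowly. It turns out that the normalization of~\cite{BL} needs no change, provided that the LQG measure is taken at the parameter $\lambda:=a/m_N$ and errors are measured relative to~$1-\lambda$.

\section{Main results}

\subsection{Uniform scaling limit}
We use the setting of~\cite{BL}. Let $D\subset\R^2$ be a bounded open set such that $D$ and $\partial D$ have finitely many connected components, each of positive diameter. Put $D^\delta:=\{x\colon \dd_\infty(x,D^{\rm c})>\delta\}$. The lattice domains $D_N\subset\Z^2$ are only required to obey $D_N\subseteq ND^{1/N}$ and, for each $\delta>0$ and all large~$N$, $D_N\supseteq ND^\delta\cap\Z^2$.

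Write $\fa(x)=g\log|x|+c_0+o(1)$ for the potential kernel, $\Pi^D$ for the harmonic measure, and $\alpha:=2/\sqrt g$. Uniformly for $x/N$ and $y/N$ in compact subsets of~$D$,
\begin{equation}\label{green}
G^{D_N}(x,y)=g\log N+c_0-\fa(x-y)+g\int\Pi^D(x/N,\dd z)\log|y/N-z|+o(1),
\end{equation}
see \cite[Appendix]{BL}. Let $h^D$ be the continuum field with covariance
\[
\wh G^D(x,y):=-g\log|x-y|+g\int\Pi^D(x,\dd z)\log|y-z|.
\]
By \eqref{green} and Skorokhod's theorem, the fields can be coupled so that
\begin{equation}\label{coupling}
h^{D_N}(\psi):=N^{-2}\sum_x\psi(x/N)h^{D_N}_x\toP h^D(\psi),\qquad \psi\in C_c^\infty(D).
\end{equation}
All results below hold under any such coupling. In particular, they imply convergence in law.

With $h^D_\epsilon$ denoting circle averages, the LQG measures (see~\cite{BP}) are the limits in probability
\begin{equation}\label{Z}
Z_\lambda(\dd x):=\tfrac12e^{2c_0\lambda^2/g}\lim_{\epsilon\downarrow0}\epsilon^{2\lambda^2}e^{\alpha\lambda h^D_\epsilon(x)}\dd x,\qquad\lambda\in[0,1).
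\end{equation}
Let $\nu_\lambda$ be the law of $\phi+\alpha\lambda\fa$, where $\phi$ is the DGFF in $\Z^2\setminus\{0\}$. This is the centered Gaussian field with covariance $\fa(x)+\fa(y)-\fa(x-y)$. Set
\[
\pi_\lambda:=e^{-\alpha\lambda s}\dd s\otimes\nu_\lambda(\dd\phi),\qquad\lambda\in[0,1].
\]
The level set at height $a$ is encoded by the measure
\[
\eta_{N,a}:=\frac1{K_N(a)}\sum_{x\in D_N}\delta_{x/N}\otimes\delta_{h^{D_N}_x-a}\otimes\delta_{\{h^{D_N}_x-h^{D_N}_{x+z}\colon z\in\Z^2\}},
\qquad K_N(a):=\frac{N^2e^{-\frac{a^2}{2g\log N}}}{\sqrt{\log N}}.
\]
A \emph{test function} is an element of $C_c(\ol D\times\R\times\R^\Lambda)$ for some finite, possibly empty, set $\Lambda\subset\Z^2\setminus\{0\}$. It is \emph{interior} if its support lies in $D\times\R\times\R^\Lambda$. Our main result is:

\begin{theorem}\label{T1}
The measures $Z_\lambda$ have a version for which, almost surely,
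\[
\lambda\mapsto\wh Z_\lambda:=\frac{Z_\lambda}{1-\lambda}
\]
extends to a weakly continuous map from $[0,1]$ to the finite measures on~$D$. For every sequence $u_N\to\infty$, every test function~$f$ and every $\epsilon>0$,
\begin{equation}\label{main}
\sup_{\epsilon\le\lambda\le1-u_N/m_N}\Bigl|\frac{\langle\eta_{N,\lambda m_N},f\rangle}{1-\lambda}-\langle\wh Z_\lambda\otimes\pi_\lambda,f\rangle\Bigr|\toP0.
\end{equation}
If $f$ is interior, this holds also with $\epsilon=0$.
\end{theorem}

We use this version of $Z_\lambda$ from now on. With $\ol K_N(a):=\int_a^\infty K_N(s)\,\dd s$, the sizes of all the level sets are given by one formula:

\begin{corollary}\label{C1}
For every sequence $u_N\to\infty$,
\[
\sup_{0\le a\le m_N-u_N}\Bigl|\frac{|\Gamma_N(a)|}{\ol K_N(a)\,Z_{a/m_N}(D)}-1\Bigr|\toP0.
\]
\end{corollary}

\subsection{Connection to critical LQG}
We normalize the critical LQG measure as in~\cite{BGL}:
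\[
Z^D(\dd x):=\lim_{\epsilon\downarrow0}\alpha\sqrt{\log(1/\epsilon)}\,\epsilon^2e^{\alpha h_\epsilon^D(x)}\dd x.
\]
The limit exists in probability and is a.s.\ non-zero \cite{DRSV,BGL}.

\begin{theorem}\label{T2}
Almost surely, $\wh Z_1=e^{2c_0/g}Z^D$ and $\min_{\lambda\in[0,1]}\wh Z_\lambda(D)>0$.
\end{theorem}

Aru, Powell and Sep\'ulveda~\cite{APS} proved that $Z_\lambda/(1-\lambda)$ tends to this multiple of $Z^D$ in probability, and we use their result to identify $\wh Z_1$. Theorem~\ref{T1} shows that the convergence is almost sure. For branching Brownian motion, the corresponding strengthening is due to Chen and Pain~\cite{CP}.

\begin{corollary}\label{C2}
{\rm(1)} If $a_N/m_N\to1$ and $m_N-a_N\to\infty$, then for every test function~$f$,
\[
\frac{m_N}{m_N-a_N}\langle\eta_{N,a_N},f\rangle\toP e^{2c_0/g}\langle Z^D\otimes\pi_1,f\rangle.
\]
{\rm(2)} Let $(\mathcal P,h^D)$ be a subsequential limit in law of $\bigl(\sum_{x\in D_N}\delta_{h^{D_N}_x-m_N},h^{D_N}\bigr)$, with the vague topology on $(-\infty,\infty]$ used for the first component. Then
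\[
\lim_{u\to\infty}\frac{\mathcal P([-u,\infty))}{u\,e^{\alpha u}}=\tfrac14e^{2c_0/g}Z^D(D)\qquad\text{a.s.}
\]
\end{corollary}

Here $\mathcal P$ is the height part of the extremal process of~\cite{BL3}. For $D_N=ND^{1/N}\cap\Z^2$, the joint limit exists along the full sequence~\cite{BGL}.

\subsection{Fluctuations}
The domains $D_N$ may approach $D$ arbitrarily slowly, so a second-order statement calls for a centering adapted to~$D_N$. We use the lattice LQG measure
\[
Z_{N,\lambda}:=\tfrac12N^{-2-2\lambda^2}\sum_{x\in D_N}e^{\alpha\lambda h^{D_N}_x}\delta_{x/N}.
\]

\begin{theorem}\label{T3}
Let $f$ be a $C^\infty$ interior test function. Then $\lambda\mapsto\langle Z_\lambda\otimes\pi_\lambda,f\rangle$ is a.s.\ analytic on $(0,1)$. For each $\lambda\in(0,1)$ and $a_N:=2\sqrt g\,\lambda\log N$,
\[
(\log N)\bigl[\langle\eta_{N,a_N},f\rangle-\langle Z_{N,\lambda}\otimes\pi_\lambda,f\rangle\bigr]\toP-\frac18\,\frac{\partial^2}{\partial\lambda^2}\langle Z_\lambda\otimes\pi_\lambda,f\rangle.
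\]
\end{theorem}

\subsection{Remarks and open problems}\label{remarks}
\ \smallskip

\noindent(1) \emph{Relation to earlier work.} We take one input from~\cite{BL} (Theorems~2.1 and~2.5 and Corollary~2.2 there; we follow the numbering of the December 2016 version). If $a_N/m_N\to\lambda\in(0,1)$, then for a constant $c(\lambda)$ and every test function~$f$,
\begin{equation}\label{BLthm}
\langle\eta_{N,a_N},f\rangle\longrightarrow c(\lambda)\langle Z_\lambda\otimes\pi_\lambda,f\rangle\quad\text{in law},
\end{equation}
and the variables $|\Gamma_N(a_N)|/K_N(a_N)$ are uniformly integrable.

Theorem~\ref{T1} solves Problem~2.6 of~\cite{BL}, which asks for a joint limit in~$\lambda$. Corollary~\ref{C2}(1) solves Problem~2.8. It shows that $m_N-a_N$ need not diverge at any minimal rate, a possibility raised there. Note that $\nu_1$ is not conditioned to be non-negative, unlike the cluster law of~\cite{BL3}. Theorem~\ref{T3} answers Problem~2.7 for the centering $Z_{N,\lambda}$.

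\smallskip\noindent(2) \emph{Optimality of the range.} The maximum minus $m_N$ tends in law to a randomly shifted Gumbel variable~\cite{BL2}. Hence, for each fixed~$u$, the set $\Gamma_N(m_N-u)$ is empty with probability bounded away from zero. Corollary~\ref{C1} thus fails for bounded~$u_N$, with any positive normalization.

Nor can one take $\epsilon=0$ in \eqref{main} for all~$f$. For $D$ a square, $D_N$ may consist of isolated vertices in a boundary layer of width $N(\log N)^{-1/4}$. These contribute far more than $K_N(0)$ values in $[-1,1]$.

\smallskip\noindent(3) \emph{Near-critical fluctuations.} We do not treat fluctuations as $\lambda\uparrow1$. In view of~\cite{CP}, one expects $1$-stable laws there.

\subsection{Proof strategy}
Given \eqref{BLthm}, the main task is to prove equicontinuity in~$\lambda$ up to $1-u_N/m_N$. In Section~\ref{S3} we replace the DGFF by a stationary field that is a Brownian motion in the scale parameter at each site. We then show that all these motions stay below one curve, which does not depend on the level.

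In Section~\ref{S4} we subtract from the smoothed number of points at depth $u$ below the maximum a multiple of the number at height $u$ \emph{above} it. This changes almost nothing, since that level is typically not reached. However, as in the reflection principle, the resulting martingale has the right order of magnitude $1-\lambda$ at all scales. Its bracket is bounded by a one-point estimate. Its increments over dyadic blocks of scales are smooth in~$u$, which gives the uniformity. Section~\ref{S5} deduces the limit theorems and Section~\ref{S6} treats the fluctuations.

Several ingredients are borrowed. Barriers of this kind go back to Bramson~\cite{Bra}; see~\cite{Mad} for log-correlated fields. The proof of Lemma~\ref{ballot} follows an idea used by Roberts~\cite{Rob}. Martingales in the scale parameter, controlled under a barrier, are standard for critical chaos \cite{DRSV,Lac}. Lemma~\ref{fixed} is in the spirit of Shamov~\cite{Sha}, and the zero-one argument for Theorem~\ref{T2} is modeled on Barral~\cite{Bar}. Section~\ref{S6} adapts the Fourier method of Biggins~\cite{Big} and Gr\"ubel and Kabluchko~\cite{GK}.

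\section{A stationary field and its barrier}\label{S3}
Throughout the proofs, $N$ is large, $n:=\log N$ and $T:=n+1$. The constants $c,C\in(0,\infty)$ never depend on~$N$. We fix a closed square $Q\supset\ol D$ and put $Q_N:=NQ\cap\Z^2$. The norm $\|w\|$ of a function on $\R^2$ is the sum of its supremum norm and its $\frac12$-H\"older seminorm.

\subsection{Reduction to a stationary field}
Let $p_s$ be the transition kernel of the rate-one simple random walk on~$\Z^2$. Its Fourier transform is strictly positive, and
\[
p_s(0)=\frac1{\pi s}+O(s^{-2}),\qquad 0\le p_s(0)-p_s(z)\le\frac{C|z|^2}{(1+s)^2},\qquad \fa(z)=\int_0^\infty[p_s(0)-p_s(z)]\,\dd s.
\]
Define $s(v)$ by $\int_0^{s(v)}p_s(0)\,\dd s=gv$, so that $1+s(v)\asymp e^{2v}$. The kernels $\kk_v:=p_{s(v)}/p_{s(v)}(0)$ are non-negative and positive definite, and they obey
\begin{equation}\label{kernel}
0\le1-\kk_v(z)\le C|z|^2e^{-2v},\qquad\sum_z\kk_v(z)\le Ce^{2v},\qquad\int_0^\infty[1-\kk_v(z)]\,\dd v=\frac{\fa(z)}g.
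\end{equation}
Let $\{X_t(x)\colon t\in[0,n],\,x\in\Z^2\}$ be the centered Gaussian process, continuous in~$t$, with
\[
E\,X_t(x)X_{t'}(y)=\int_0^{t\wedge t'}\kk_{n-s}(x-y)\,\dd s.
\]
It has independent increments in~$t$, and each $X_\cdot(x)$ is a standard Brownian motion. We write $\FF_t$ for its filtration.

\begin{lemma}\label{couple}
For each compact $B\subset D$, one can couple $h^{D_N}$ with $X$ so that
\[
h^{D_N}_x/\sqrt g=X_n(x)+\varphi_N(x/N),\qquad x\in NB\cap\Z^2,
\]
where $\varphi_N$ are random functions on $\R^2$ whose norms $\|\varphi_N\|$ are tight.
\end{lemma}

The function $\varphi_N$ is not independent of~$X$. This coupling will be used only to prove statements about the law of~$h^{D_N}$.

\begin{proof}
Let $R$ be a centered Gaussian field, independent of $X$, with $R(0)=0$ and
\[
E(R(x)-R(y))^2=2\int_n^\infty[1-\kk_v(x-y)]\,\dd v\le C|x-y|^2/N^2.
\]
Then $\chi:=X_n+R$ obeys $E(\chi(x)-\chi(y))^2=2\fa(x-y)/g$. Let $\mathsf H(x,\cdot)$ be the exit distribution from $D_N$ of the walk started at~$x$. Recall that
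\[
G^{D_N}(x,y)=\sum_z\mathsf H(x,z)\fa(z-y)-\fa(x-y),
\]
and that the right-hand side vanishes for $y\notin D_N$. A covariance computation then shows that $\sqrt g(\chi-\mathsf H\chi)$ is a DGFF in~$D_N$. So we need to control $R-\mathsf H\chi$.

For $|z-z'|\le CN$, \eqref{kernel} gives $EX_n(z)X_n(z')=n-\fa(z-z')/g+O(1)$. Hence
\[
\Var(\mathsf HX_n(x))=n-G^{D_N}(x,x)/g+O(1).
\]
By \eqref{green}, this is bounded for $x/N$ in a compact neighborhood of~$B$. The same is then true of $\Var(\mathsf H\chi(x))$.

For any $\Upsilon$ of unit $L^2$ norm, $x\mapsto E[\Upsilon\,\mathsf H\chi(x)]$ is harmonic and bounded there. The difference estimate for harmonic functions \cite[Theorem~6.3.8]{LL} therefore gives $E(\mathsf H\chi(x)-\mathsf H\chi(y))^2\le C|x-y|^2/N^2$ on~$NB$. By Dudley's bound on the modulus of continuity, the supremum and $\frac12$-H\"older norms of $x/N\mapsto(R-\mathsf H\chi)(x)$ on $B$ are tight. Extend this function to $\R^2$ with the same norms.
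\end{proof}

\subsection{The barrier}
For $t\in[0,n]$ define
\[
\sigma_t:=T-t,\qquad\rho_t:=\frac{t\sigma_t}T,\qquad b(t):=2t-\frac34\log\frac T{\sigma_t}.
\]
Note that $1/\rho_t=1/t+1/\sigma_t$. So $\frac12(t\wedge\sigma_t)\le\rho_t\le t\wedge\sigma_t$, and $\rho_t\ge\frac12$ on $[1,n]$.

\begin{lemma}\label{ballot}
Let $B$ be a standard Brownian motion, $A\ge1$ and $Y_s:=A+b(s)-B_s$. There is an absolute constant $C$ such that, for $t\in[1,n]$ and $y>0$,
\[
P\bigl(Y>0\text{ on }[0,t],\ Y_t\in\dd y\bigr)\le CAe^{-A/2}\rho_t^{-3/2}\,y\,e^{2y-2t-\frac{(y-A)^2}{2t}}\,\dd y.
\]
\end{lemma}

\begin{proof}
We have $b'(s)=2-\frac3{4\sigma_s}\in[\frac54,2]$. By Girsanov's theorem and integration by parts, the density of the law of $Y$ with respect to Brownian motion started at $A$ is
\[
\exp\Bigl\{b'(0)(Y_t-A)+\frac34\int_0^t\frac{Y_s-Y_t}{\sigma_s^2}\,\dd s-\frac12\int_0^tb'(s)^2\,\dd s\Bigr\}.
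\]
For $Y_t=y$ the first term is at most $2y-\frac54A$. The last term is at most $-2t+\frac32\log(T/\sigma_t)$.

Conditioned on being positive and ending at~$y$, the Brownian motion is a three-dimensional Bessel bridge. Hence $Y_s-y\le A+|\beta_s|$, where $\beta$ is a Brownian bridge in $\R^3$ from $0$ to~$0$. The coordinates of $\beta_s$ have variance at most $\sigma_s$. Moreover, $\int_0^t\sigma_s^{-2}\dd s\le1$ and $\int_0^t\sigma_s^{-3/2}\dd s\le2$. By Jensen's inequality, the exponential of the middle term has conditional mean at most $Ce^{3A/4}$.

Finally, the reflection principle bounds the density at $y$ of Brownian motion killed at zero by $CAy\,t^{-3/2}e^{-(y-A)^2/2t}$.
\end{proof}

In particular, for all $y\in\R$ and $t\in\{0\}\cup[1,n]$,
\begin{equation}\label{ballot2}
P\bigl(Y>0\text{ on }[0,t],\ Y_t\le y\bigr)\le CAe^{-A/2}(1+\rho_t)^{-3/2}e^{3y-2t}.
\end{equation}
Define the stopping time
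\[
\tau_A:=\inf\Bigl\{t\in[0,n]\colon\max_{x\in Q_N}X_t(x)\ge b(t)+A\Bigr\},\qquad\inf\emptyset:=\infty.
\]

\begin{lemma}\label{barrier}
There is $C=C(Q)$ such that $P(\tau_A\le n)\le CAe^{-A/2}$ for all $A\ge1$.
\end{lemma}

\begin{proof}
Fix an integer $k\in[0,n]$ and split $Q_N$ into at most $Ce^{2k}$ sets of diameter at most $e^{n-k}$. Consider one such set $S$, pick $x\in S$, and let $Y_t:=A+b(t)-X_t(x)$. With $\Delta_i:=X_{k-i+1}-X_{k-i}$, put
\[
O_0:=\max_{x'\in S}\ \max_{k\le t\le(k+1)\wedge n}|X_t(x')-X_k(x')|,\qquad O_i:=\max_{x'\in S}|\Delta_i(x')-\Delta_i(x)|,\quad1\le i\le k.
\]
By \eqref{kernel}, Dudley's bound and Gaussian concentration, $P(O_i\ge ve^{-i})\le Ce^{-cv^2}$ for all $v\ge0$.

Suppose that $\tau_A\in(k,k+1]$ and that the barrier is hit at a point of~$S$. Then $Y>0$ on $[0,k]$ and, since $b$ is increasing, $Y_k\le\sum_iO_i$. Let $j:=\lfloor Y_k\rfloor$. As $\sum_ie^{-i/2}<3$, the event
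\[
F_{ij}:=\{O_i\ge\tfrac13je^{-i/2}\}
\]
occurs for some $i\le k$. When $j=0$ we take $i=0$.

We have $P(F_{ij})\le Ce^{-cj^2e^i}$. The pair $(F_{ij},Y_k-Y_{k-i})$ is independent of $\FF_{k-i}$. Applying \eqref{ballot2} at time $k-i$ and then the Cauchy--Schwarz inequality,
\begin{align*}
P\bigl(Y>0\text{ on }[0,k],\,Y_k\le j+1,\,F_{ij}\bigr)
&\le\frac{CAe^{-A/2}e^{-2(k-i)}}{(1+\rho_{k-i})^{3/2}}\,E\bigl[e^{3j-3(Y_k-Y_{k-i})};F_{ij}\bigr]\\
&\le\frac{CAe^{-A/2}e^{-2k}}{(1+\rho_{k-i})^{3/2}}\,e^{C(i+j)-cj^2e^i}.
\end{align*}
Summing over $S$ cancels $e^{-2k}$. For fixed $i$, the sum of $(1+\rho_{k-i})^{-3/2}$ over $k$ is bounded. The remaining sum, over $(i,j)=(0,0)$ and over $i\ge0$, $j\ge1$, converges.
\end{proof}

\section{Moment calculations for all levels at once}\label{S4}

\subsection{A reflected martingale}\label{S41}
Fix a finite set $\Lambda\subset\Z^2\setminus\{0\}$ and $\xi\in\R^\Lambda$, and let
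\[
L_t(x):=\sum_{z\in\Lambda}\xi_z\bigl[X_t(x)-X_t(x+z)\bigr],\qquad\cc_t:=E\,X_t(x)L_t(x),\qquad\vv_t:=E\,L_t(x)^2.
\]
By \eqref{kernel}, $\cc_t$ and $\vv_t$ are bounded uniformly in $t$ and~$N$, and $\cc_n,\vv_n$ have limits $\cc_\infty,\vv_\infty$ as $N\to\infty$. Put
\[
\EE_t(x):=e^{L_t(x)-\vv_t/2},\qquad\wt X_t(x):=X_t(x)-\cc_t,\qquad m:=2T-\tfrac34\log T,\qquad\mu:=m/T.
\]
For $a\in\R$ and $u\in[1,2T]$, the functions
\[
\Psi_a(t,\omega):=\sqrt{\frac T{\sigma_t}}\exp\Bigl\{\frac{a^2}{2T}-\frac{(a-\omega)^2}{2\sigma_t}\Bigr\},\qquad H_u:=\frac Tu\bigl(\Psi_{m-u}-\Psi_{m+u}\bigr)
\]
are annihilated by $\partial_t+\frac12\partial_\omega^2$. Given a deterministic $w\colon Q_N\to[-1,1]$, define
\begin{align*}
W(u)&:=\frac T{uN^2}\sum_{x\in Q_N}w(x)\,\EE_n(x)\,\Psi_{m-u}(n,\wt X_n(x)),\\
M_t(u)&:=\frac1{N^2}\sum_{x\in Q_N}w(x)\,\EE_t(x)\,H_u(t,\wt X_t(x)).
\end{align*}
Thus $W(u)$ is a smoothed count of the points near height $m-u$. The key estimate of the paper is:

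\begin{proposition}\label{key}
For each $A\ge1$ there is $C=C(A,\xi,\Lambda,Q)$ such that, for all $w$ as above, all $t_0\in[1,T/2]$ and all $u_0\in[1,2T]$,
\[
E\Bigl[\,\sup_{u_0\le u\le2T}|W(u)-M_{t_0}(u)|\,;\,\tau_A>n\Bigr]\le C\bigl(t_0^{-1/5}+u_0^{-2/5}\bigr).
\]
\end{proposition}

The proof rests on a deterministic bound. Let $\kappa_t:=\sqrt{t/(\sigma_tT)}$.

\begin{lemma}\label{pointwise}
For each $A'\ge1$ there is $C$ such that the following holds. If $t\in[1,n]$, $u\in[1,2T]$, $y>0$ and $|\omega-(b(t)-y)|\le2A'$, then for $i,j\in\{0,1\}$,
\[
\bigl|\partial_\omega^i\partial_u^jH_u(t,\omega)\bigr|^2\,e^{2y-4t-\frac{(y-A')^2}{2t}}\le C\kappa_t^{2j}\rho_t^{1/10}e^{-y/10-\kappa_tu/20}.
\]
\end{lemma}

\begin{proof}
Drop the index $t$, and set $z:=\mu t-\omega$ and $\theta:=\kappa u$. Expanding the squares gives
\[
\Psi_{m\mp u}(t,\omega)=\sqrt{T/\sigma}\,\exp\Bigl\{\frac{\mu^2t}2-\mu z-\frac{z^2}{2\sigma}-\frac{\theta^2}2\pm\frac{uz}\sigma\Bigr\}.
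\]
Since $u/\sigma=\theta/\sqrt\rho$, it follows that
\begin{equation}\label{Hform}
H_u(t,\omega)=2(T/\sigma)^{3/2}\,e^{\frac{\mu^2t}2-\mu z}\,e^{-\frac{z^2}{2\sigma}-\frac{\theta^2}2}\int_0^z\cosh\bigl(\theta z'/\sqrt\rho\bigr)\,\dd z'.
\end{equation}

Let $d:=b(t)-\mu t=\frac34[\frac tT\log T-\log\frac T\sigma]$. This is concave in $t$, vanishes at $0$ and exceeds $-1$ at~$n$. It is at most $\frac34\log\sigma$, and also at most $\frac34\frac tT\log T\le\frac34\log(1+t)$. Hence $|d|\le C\log(2+\rho)$. As $z=y-d+O(1)$ and $2-\mu=O(T^{-1}\log T)$,
\[
(T/\sigma)^{3/2}e^{\frac{\mu^2t}2-\mu z}=e^{2t-\mu y+\frac12(2-\mu)^2t-(2-\mu)d+O(1)}\le Ce^{2t-\mu y}.
\]
Now differentiate \eqref{Hform} and use $\sigma\ge1$, $\rho\ge\frac12$ and $1/\rho=1/t+1/\sigma$. The left-hand side in the lemma is then at most $C\kappa^{2j}(1+|z|+\theta)^6e^{\mathcal X}$, where
\[
\mathcal X:=-(2\mu-2)y+\frac{z^2}t-\frac{(y-A')^2}{2t}-\Bigl(\frac{|z|}{\sqrt\rho}-\theta\Bigr)^2.
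\]
We have $\bigl||z|-y\bigr|\le C\sqrt\rho\le C\sqrt t$, and $2\mu-2\ge1.9$ for large~$N$. So, with $\Delta:=y/\sqrt\rho-\theta$,
\[
\mathcal X\le C-1.9\,y+0.6\,y^2/t-0.9\,\Delta^2.
\]
Since $\theta\sqrt\rho=ut/T\le2t$ and $\rho\le t$, we have $\Delta^2\ge((y-2t)^+)^2/t$. The inequality
\[
0.6\,v^2-0.8\,((v-2)^+)^2\le1.6\,v,\qquad v\ge0,
\]
is clear for $v\le2$, and for $v\ge2$ it reads $0.2(v-4)^2\ge0$. Taking $v=y/t$ yields $\mathcal X\le C-0.3\,y-0.1\,\Delta^2$.

Finally, $\theta\le\sqrt2\,y+1+\Delta^2$, and so $\mathcal X\le C-0.15\,y-0.1\,\theta$. The polynomial factor is at most $C\rho^{1/10}e^{(y+\theta)/20}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Let $q\in\{1,2\}$. Tilting by $e^{qL_t(x)-q^2\vv_t/2}$ adds $q\cc_s$ to $X_s(x)$ for $s\le t$. Choose $A'\ge A+2\sup_{s,N}|\cc_s|$. Lemma~\ref{ballot} then gives, for $t\in[1,n]$ and $F\ge0$,
\begin{equation}\label{tilt}
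E\bigl[\EE_t(x)^qF(\wt X_t(x));\tau_A>t\bigr]\le C\rho_t^{-3/2}\int_0^\infty F(\omega_y)\,y\,e^{2y-2t-\frac{(y-A')^2}{2t}}\,\dd y,
\end{equation}
where $\omega_y:=b(t)-y+A'+(q-1)\cc_t$.

\smallskip\emph{Step 1: The bracket.} By It\^o's formula, $M_t(u)$ is a martingale with
\[
\dd M_t(u)=N^{-2}\sum_xw(x)\,\EE_t(x)\bigl[\partial_\omega H_u\,\dd X_t(x)+H_u\,\dd L_t(x)\bigr].
\]
The same holds for $\partial_uM_t(u)$, with $\partial_uH_u$ in place of~$H_u$. By \eqref{kernel}, convolution with $\kk_{n-t}$ has norm at most $CN^2e^{-2t}$ on $\ell^2(\Z^2)$. Hence, for $j\in\{0,1\}$,
\[
\frac{\dd}{\dd t}\langle\partial_u^jM(u)\rangle_t\le\frac{Ce^{-2t}}{N^2}\sum_{x\in Q_N}\EE_t(x)^2\sum_{i=0,1}\bigl|\partial_\omega^i\partial_u^jH_u(t,\wt X_t(x))\bigr|^2.
\]
Combining this with \eqref{tilt} for $q=2$ and with Lemma~\ref{pointwise}, we get
\begin{equation}\label{bracket}
\frac{\dd}{\dd t}E\langle\partial_u^jM(u)\rangle_{t\wedge\tau_A}\le C\kappa_t^{2j}\rho_t^{-7/5}e^{-\kappa_tu/20},\qquad t\in[1,n].
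\end{equation}

\emph{Step 2: The supremum over $u$.} Cut $[t_0,n]$ at $T/2$ and at the points $2^\ell$ and $T-2^\ell$ with $1\le2^\ell\le T/2$. Each resulting interval $J$ has an index $\ell$ such that $2^\ell\le t\wedge\sigma_t\le2^{\ell+1}$ on~$J$. It has length at most $2^\ell$, and on it $\rho_t\asymp2^\ell$ and $\kappa_t\asymp\kappa_J:=\min_J\kappa$.

Let $\Delta_J(u)$ be the increment of $M_{t\wedge\tau_A}(u)$ over~$J$. By \eqref{bracket},
\[
\|\partial_u^j\Delta_J(u)\|_2\le C\kappa_J^j\,2^{-\ell/5}e^{-\kappa_Ju/40},\qquad j\in\{0,1\}.
\]
Therefore
\[
E\sup_{u_0\le u\le2T}|\Delta_J(u)|\le\|\Delta_J(u_0)\|_2+\int_{u_0}^{2T}\|\partial_u\Delta_J(u)\|_2\,\dd u\le C2^{-\ell/5}e^{-\kappa_Ju_0/40}.
\]
The intervals to the left of $T/2$ have $2^{\ell+1}\ge t_0$, so they contribute at most $Ct_0^{-1/5}$ in total. Those to the right have $\kappa_J\ge2^{-\ell/2-1}$, so they contribute at most
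\[
C\sum_{\ell\ge0}2^{-\ell/5}e^{-cu_02^{-\ell/2}}\le Cu_0^{-2/5}.
\]
This proves the claim with $M_n(u)$ in place of $W(u)$.

\smallskip\emph{Step 3: The reflected term.} The difference $W(u)-M_n(u)$ is $W(u)$ with $\Psi_{m-u}$ replaced by $\Psi_{m+u}$. We have $T^{3/2}N^{-2}e^{m^2/2T}\le C$ and $(m+u)^2/2T\le m^2/2T+3u$. On $\{\tau_A>n\}$, the value $\omega=\wt X_n(x)$ obeys $m-\omega\ge-C$. So
\[
\frac T{uN^2}\Psi_{m+u}(n,\omega)\le Ce^{Cu-u^2/2}e^{-(m-\omega)^2/2}\le Ce^{-u_0}e^{-(m-\omega)^2/2},\qquad u_0\le u\le2T.
\]
Since $m=b(n)+2$, \eqref{tilt} with $q=1$ shows that $\sum_x\EE_n(x)e^{-(m-\wt X_n(x))^2/2}$ has bounded mean on $\{\tau_A>n\}$. The reflected term thus contributes at most $Ce^{-u_0}$.
\end{proof}

The coarse part $M_{t_0}$ is easy to handle:

\begin{lemma}\label{coarse}
For each fixed $t_0\ge1$ there is $C=C(t_0,\xi,\Lambda)$ such that, for large $N$,
\[
E\sup_{1\le u\le2T}\bigl(|M_{t_0}(u)|+T|\partial_uM_{t_0}(u)|\bigr)\le CN^{-2}\sum_x|w(x)|.
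\]
\end{lemma}

\begin{proof}
With $\sigma:=T-t_0\ge T/2$,
\[
\Psi_{\gamma T}(t_0,\omega)=\sqrt{T/\sigma}\,\exp\Bigl\{\frac T\sigma\Bigl(\gamma\omega-\frac{\gamma^2t_0}2\Bigr)-\frac{\omega^2}{2\sigma}\Bigr\}.
\]
The first two $\gamma$-derivatives of this are bounded by $Ce^{C|\omega|}$ for $|\gamma|\le4$. Now use $H_u=-\int_{-1}^1\partial_\gamma\Psi_{\gamma T}\big|_{\gamma=\mu+vu/T}\,\dd v$.
\end{proof}

\subsection{Equicontinuity}
Decreasing $u_N$ only strengthens our theorems, so we assume from now on that $u_N=o(n)$. Let $\lambda_N:=1-u_N/m_N$. We call a sequence of random functions $F_N$ on $[0,\lambda_N]$ \emph{tight} if $F_N(\cdot\wedge\lambda_N)$ is tight in $C([0,1])$. Put
\[
\wh\eta_{N,\lambda}:=\frac{\eta_{N,\lambda m_N}}{1-\lambda},
\]
and let $\wt\eta_{N,\lambda}$ be the same measure with $h^{D_N}$ and $D_N$ replaced by $\sqrt gX_n$ and~$Q_N$.

\begin{proposition}\label{tight}
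For each interior test function $f$, the functions $\lambda\mapsto\langle\wh\eta_{N,\lambda},f\rangle$ are tight.
\end{proposition}

\begin{proof}
We first consider $\wt\eta_{N,\lambda}$ and functions of the form
\begin{equation}\label{special}
f(x,s,\phi)=w(x)\exp\Bigl\{-\tfrac12(s/\sqrt g-\beta)^2+\xi\cdot\phi/\sqrt g\Bigr\},\qquad |w|\le1,\quad\beta\in\R.
\end{equation}
Let $u(\lambda):=m-\lambda m_N/\sqrt g-\beta+\cc_n$. Then $u(\lambda)=(1-\lambda)m_N/\sqrt g+O(1)$. For $\lambda\in[0,\lambda_N]$ and large~$N$, this lies in $[u_N/2,2T]$. Comparing definitions, with the weight $w(\cdot/N)$ used in~$W$,
\begin{equation}\label{WtoEta}
\langle\wt\eta_{N,\lambda},f\rangle=q_N(\lambda)\,W(u(\lambda)),
\end{equation}
where
\[
q_N(\lambda):=\frac{u(\lambda)}{(1-\lambda)T}\sqrt{\frac nT}\,\exp\Bigl\{\frac{\lambda^2m_N^2}{2gn}-\frac{(m-u(\lambda))^2}{2T}+\frac{\vv_n}2\Bigr\}.
\]
As $u_N\to\infty$, we have $q_N(\lambda)=2e^{2\lambda^2-2\lambda(\beta-\cc_\infty)+\vv_\infty/2}+o(1)$ uniformly on $[0,\lambda_N]$.

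By Lemma~\ref{coarse}, the functions $\lambda\mapsto M_{t_0}(u(\lambda))$ have tight Lipschitz norms for each fixed~$t_0$. By Proposition~\ref{key} and Lemma~\ref{barrier}, they approximate $W(u(\lambda))$ uniformly in probability as $N\to\infty$ and then $t_0\to\infty$. So $\langle\wt\eta_{N,\cdot},f\rangle$ is tight for $f$ as in \eqref{special}.

Next let
\[
f_0:=e^{-s^2/2g}\cosh(s/\sqrt g)\prod_{z\in\Lambda}\cosh(\phi_z/\sqrt g).
\]
Let $\mathcal B$ be the space of $f$ with $f/f_0\in C_0(Q\times\R\times\R^\Lambda)$, normed by $\sup|f/f_0|$. The functions \eqref{special} with $w$ continuous and $|\beta|,|\xi_z|<1$ span a dense subspace of~$\mathcal B$. This follows from the Hahn--Banach theorem and the uniqueness of Laplace transforms.

Since $f_0$ is a linear combination of functions \eqref{special}, $\sup_\lambda\langle\wt\eta_{N,\lambda},f_0\rangle$ is tight. This quantity bounds the norm of $\wt\eta_{N,\lambda}$ as a functional on~$\mathcal B$. Approximating by finite nets, we conclude that $\langle\wt\eta_{N,\cdot},f_N\rangle$ is tight for every tight sequence of random elements $f_N$ of $\mathcal B$, however they depend on~$X$.

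Finally, let $f$ be an interior test function. Apply Lemma~\ref{couple} with $B$ a neighborhood of its spatial support. Then $\langle\wh\eta_{N,\lambda},f\rangle=\langle\wt\eta_{N,\lambda},f_N\rangle$ for large~$N$, where
\[
f_N(x,s,\phi):=f\Bigl(x,\ s+\sqrt g\,\varphi_N(x),\ \bigl(\phi_z+\sqrt g\,[\varphi_N(x)-\varphi_N(x+z/N)]\bigr)_{z\in\Lambda}\Bigr).
\]
The sequence $f_N$ is tight in $\mathcal B$ by the Arzel\`a--Ascoli theorem.
\end{proof}

\subsection{Negligible contributions}
Define $\wh K_N(a):=(1-a/m_N)\ol K_N(a)$, which is decreasing on $[0,m_N]$, and let $u_N':=\sqrt{u_N}$.

\begin{lemma}\label{top}
For each compact $B\subset D$, we have $|\Gamma_N(m_N-u_N')\cap NB|/\wh K_N(m_N-u_N)\toP0$.
\end{lemma}

\begin{proof}
Use Lemma~\ref{couple} and restrict to the event $\{\tau_A>n,\ \|\varphi_N\|\le A\}$. For large $A$, its probability is close to one uniformly in~$N$. On this event, every point counted in the numerator has $A+b(n)-X_n(x)\le u_N'/\sqrt g+2A$. By \eqref{ballot2}, the numerator has mean at most $C_Ae^{Cu_N'}$ there.

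On the other hand, $K_N(m_N)\sim n$ and $K_N(m_N-v)\ge K_N(m_N)e^{cv}$ for $v\in[0,m_N]$. So the denominator is at least $ce^{cu_N}$.
\end{proof}

\begin{lemma}\label{thin}
For each $\epsilon>0$ there is $\delta>0$ such that, for all deterministic sets $B_N\subseteq D_N$ with $|B_N|\le\delta N^2$,
\[
\limsup_{N\to\infty}P\Bigl(\exists a\in[0,m_N-u_N]\colon|\Gamma_N(a)\cap B_N|>\epsilon\wh K_N(a)\Bigr)\le\epsilon.
\]
\end{lemma}

\begin{proof}
Assume first that $B_N\subset NB$ for a fixed compact $B\subset D$. Take $f$ as in \eqref{special} with $w(\cdot/N)=1_{B_N}$, $\beta=0$ and $\xi=0$, and let
\[
\Theta_N:=\sup_{0\le\lambda\le1-u_N'/m_N}\langle\wt\eta_{N,\lambda},f\rangle.
\]
By \eqref{WtoEta}, Proposition~\ref{key} and Lemmas~\ref{barrier} and~\ref{coarse}, $\Theta_N\to0$ in probability as $N\to\infty$ and then $\delta\downarrow0$. By Lemma~\ref{couple}, there are tight variables $\Xi_N$, not depending on $B_N$, such that
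\[
\#\{x\in B_N\colon h^{D_N}_x\in[a',a'+1)\}\le\Xi_N\Theta_N(1-a'/m_N)K_N(a'),\qquad0\le a'\le m_N-u_N'.
\]
Summing over $a'\in\{a,a+1,\dots\}$ in this range gives at most $C\Xi_N\Theta_N\wh K_N(a)$. The remaining points are covered by Lemma~\ref{top}.

In general, take an open square $\wt D\supset\ol D$. By the Gibbs--Markov property, $h^{\wt D_N}=h^{D_N}+\varphi$ with $\varphi$ symmetric and independent of~$h^{D_N}$. Condition on $h^{D_N}$, and suppose that some level $a$ violates the bound. With probability at least $\frac12$, we have $\varphi\ge0$ on at least half of $\Gamma_N(a)\cap B_N$. So the probability in the lemma is at most twice the one for $\wt D$ and $\epsilon/2$. The first case applies to the latter, with $B:=\ol D$ and a larger square~$Q$.
\end{proof}

\section{Proofs of main theorems}\label{S5}
We now return to the coupling \eqref{coupling}. First we upgrade \eqref{BLthm} to convergence in probability.

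\begin{lemma}\label{fixed}
If $a_N/m_N\to\lambda\in(0,1)$ and $f$ is an interior test function, then
\[
V_N:=\langle\eta_{N,a_N},f\rangle\toP V:=\langle Z_\lambda\otimes\pi_\lambda,f\rangle.
\]
\end{lemma}

\begin{proof}
We may assume $f\ge0$. Fix $\psi\in C_c^\infty(D)$ and let $r_D(x):=\exp\int\Pi^D(x,\dd z)\log|x-z|$. Note that $2\pi g=4$. By \eqref{green}, the density of $h_x^{D_N}$ at $a_N+s$ is
\[
(1+o(1))\,\frac{K_N(a_N)}{N^2}\,\tfrac12e^{2c_0\lambda^2/g}\,r_D(x/N)^{2\lambda^2}e^{-\alpha\lambda s}.
\]
Given this value, the pair $\bigl((h^{D_N}_x-h^{D_N}_{x+z})_{z\in\Lambda},\,h^{D_N}(\psi)\bigr)$ is Gaussian. By \eqref{green} again, its two components are asymptotically independent. The first has limit law $\nu_\lambda$, and the second is asymptotically distributed as $h^D(\psi)+\alpha\lambda\wh G^D\psi(x/N)$. All this is uniform on the support of~$f$. Therefore
\begin{align*}
\lim_{N\to\infty}E\bigl[V_Ne^{ih^{D_N}(\psi)}\bigr]
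&=\int\tfrac12e^{2c_0\lambda^2/g}r_D(x)^{2\lambda^2}\,E\bigl[e^{ih^D(\psi)+i\alpha\lambda\wh G^D\psi(x)}\bigr]\,f\,\dd x\,\dd\pi_\lambda\\
&=E\bigl[Ve^{ih^D(\psi)}\bigr].
\end{align*}
The last step is Girsanov's theorem applied to \eqref{Z}.

The $V_N$ are uniformly integrable by Section~\ref{remarks}(1). Taking $\psi=0$ thus shows that $c(\lambda)=1$ in \eqref{BLthm}. Let $(V',V,h^D)$ be a subsequential limit in law of $(V_N,V,h^D)$. The display gives $E(V'\,|\,h^D)=V$, while $V'$ and $V$ have the same law. Strict convexity of $v\mapsto e^{-v}$ forces $V'=V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
\emph{Step 1: Interior test functions.} By Proposition~\ref{tight} and Lemma~\ref{fixed}, $\langle\wh\eta_{N,\lambda\wedge\lambda_N},f\rangle$ converges in probability, uniformly on $[0,1]$, to a continuous process. For each $\lambda\in(0,1)$, this process a.s.\ equals $\langle Z_\lambda\otimes\pi_\lambda,f\rangle/(1-\lambda)$.

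Apply this to $f=w(x)f_1(s)$, with a fixed non-zero $f_1\ge0$ and $w$ in a countable dense subset of $C_c(D)$. We obtain a vaguely continuous family $\{\wh Z_\lambda\colon\lambda\in[0,1]\}$ of Radon measures on $D$ that is a version of $Z_\lambda/(1-\lambda)$. (At $\lambda=0$ we use that $\langle Z_\lambda,w\rangle\to\langle Z_0,w\rangle$ in $L^2$ as $\lambda\downarrow0$.) For general interior $f$, the limit process and $\langle\wh Z_\lambda\otimes\pi_\lambda,f\rangle$ are continuous and agree at rational $\lambda\in(0,1)$. This proves \eqref{main} with $\epsilon=0$ for interior~$f$.

\smallskip\emph{Step 2: Level sets.} We claim that, for $w\in C_c(D)$,
\begin{equation}\label{levels}
\sup_{0\le a\le m_N-u_N}\Bigl|\frac1{\wh K_N(a)}\sum_{x\in\Gamma_N(a)}w(x/N)-\langle\wh Z_{a/m_N},w\rangle\Bigr|\toP0.
\end{equation}
We may assume $w\ge0$. Apply Step~1 with $u_N'$ in place of $u_N$, squeezing $1_{[0,1)}(s)$ between continuous functions. Note that $K_N(a'+s)/K_N(a')=e^{-\alpha sa'/m_N}+o(1)$ for $s\in[0,1]$. We get
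\[
\sum_{x\in D_N}w(x/N)1_{\{h^{D_N}_x\in[a',a'+1)\}}=\Bigl(1-\frac{a'}{m_N}\Bigr)\bigl[\langle\wh Z_{a'/m_N},w\rangle+o(1)\bigr]\int_{a'}^{a'+1}K_N(s)\,\dd s,
\]
where $o(1)\to0$ in probability uniformly in $a'\in[0,m_N-u_N']$.

Sum this over $a'=a+j$ in that range, and use Lemma~\ref{top} for the remaining points. The weights $\ol K_N(a)^{-1}\int_{a+j}^{a+j+1}K_N$, $j\ge0$, form the law of the integer part of the overshoot over $a$ of a centered normal variable of variance~$gn$. The mean of this law is at most $C\min\{\sqrt n,n/a\}$, which is $o(m_N-a)$ uniformly in $a\in[0,m_N-u_N]$. So the weights concentrate on $j=o(m_N-a)$. Uniform continuity of $\lambda\mapsto\langle\wh Z_\lambda,w\rangle$ now gives \eqref{levels}.

\smallskip\emph{Step 3: The boundary.} Let $B_N:=D_N\setminus ND^\delta$. For $N\ge1/\delta$ and $x\in B_N$, the squares $x/N+[0,1/N)^2$ are disjoint subsets of $D\setminus D^{2\delta}$. Hence $|B_N|\le N^2\,{\rm Leb}(D\setminus D^{2\delta})$, and Lemma~\ref{thin} applies for small~$\delta$.

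Combine that lemma with \eqref{levels}, for functions $w\in C_c(D)$ increasing to the indicator of $D\setminus\ol{D^\delta}$. This shows that
\[
\sup_{\lambda\in[0,1]}\wh Z_\lambda\bigl(D\setminus\ol{D^\delta}\bigr)\longrightarrow0\qquad\text{as }\delta\downarrow0
\]
in probability and so, by monotonicity, almost surely. Thus the measures $\wh Z_\lambda$ are finite and weakly continuous in~$\lambda$. By Lemma~\ref{thin}, \eqref{levels} extends to all $w\in C(\ol D)$.

A general test function obeys $|f|\le C1_{\{s\ge-R\}}$ for some~$R$. For $\lambda\in[\epsilon,\lambda_N]$ we have
\[
\wh K_N(\lambda m_N-R)\le C_{\epsilon,R}\,(1-\lambda)K_N(\lambda m_N).
\]
By Lemma~\ref{thin}, the contribution of $B_N$ to $\langle\wh\eta_{N,\lambda},f\rangle$ is therefore uniformly small. This reduces \eqref{main} to Step~1.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
For simply connected domains, \cite[Theorem~1.1]{APS} says, in our normalization, that $Z_\lambda/(1-\lambda)\to e^{2c_0/g}Z^D$ weakly in probability as $\lambda\uparrow1$. In any disc inside~$D$, the field $h^D$ is the Dirichlet field of that disc plus an independent harmonic function. So the same convergence holds locally in~$D$, which identifies $\wh Z_1$.

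In particular, $\wh Z_\lambda(D)>0$ a.s.\ for each fixed $\lambda\in[0,1]$. By continuity, each $\lambda$ has a deterministic closed neighborhood $I$ in $[0,1]$ such that $\{\min_{\lambda'\in I}\wh Z_{\lambda'}(D)>0\}$ has positive probability. Adding $\psi\in C_c^\infty(D)$ to $h^D$ a.s.\ multiplies every $\wh Z_{\lambda'}$ by $e^{\alpha\lambda'\psi}$, and so preserves this event. Such $\psi$ are dense in the Cameron--Martin space. By the zero-one law for Gaussian measures \cite[Section~2.5]{Bog}, the event has probability one. Now cover $[0,1]$ by finitely many such~$I$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
Take $w=1$ in \eqref{levels}, as permitted by Step~3. Divide by $\wh Z_{a/m_N}(D)$, which is bounded away from zero by Theorem~\ref{T2}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C2}]
Part (1) follows from Theorems~\ref{T1} and~\ref{T2} with $u_N:=m_N-a_N$.

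For part (2), fix $\epsilon>0$. Corollary~\ref{C1} holds for every $u_N\to\infty$. So there is $u_0$ such that, for all large~$N$, the supremum there over $a\in[0,m_N-u_0]$ exceeds $\epsilon$ with probability at most~$\epsilon$. For fixed $u>0$ we have $\ol K_N(m_N-u)\sim\alpha^{-1}ne^{\alpha u}$, and hence
\[
\ol K_N(m_N-u)\,Z_{1-u/m_N}(D)\longrightarrow\tfrac14ue^{\alpha u}\wh Z_1(D)\qquad\text{a.s.}
\]
Pass to the limit for finitely many $u\ge u_0$ at which $\mathcal P(\{-u\})=0$ a.s. Then let these exhaust a countable dense set, and use monotonicity in~$u$. With probability at least $1-\epsilon$, we obtain
\[
\sup_{u>u_0}\Bigl|\frac{\mathcal P([-u,\infty))}{\frac14ue^{\alpha u}\wh Z_1(D)}-1\Bigr|\le\epsilon.
\]
As $\epsilon$ was arbitrary, the claim follows from Theorem~\ref{T2}.
\end{proof}

\section{Proof of the fluctuation theorem}\label{S6}
Fix a compact interval $I\subset(0,2)$. Let $\zeta=\gamma+i\theta$ with $\gamma\in I$ and $\theta\in\R$. For $\xi\in\R^\Lambda$ and $L$ as in Section~\ref{S41}, define
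\[
e_t^\xi(x):=E\bigl[e^{\zeta X_n(x)-\zeta^2n/2+iL_n(x)}\,\big|\,\FF_t\bigr],\qquad S_t^\xi(w):=N^{-2}\sum_{x\in Q_N}w(x/N)\,e_t^\xi(x).
\]
Here $w$ is complex-valued. In this section, constants do not depend on $\zeta$ or~$\xi$.

\begin{lemma}\label{complex}
There are $c_1=c_1(I)>0$ and $C_1=C_1(\Lambda)$ such that, for each $A\ge1$, all integers $k\ge0$ and all $t\in[k,(k+1)\wedge n]$,
\[
E\Bigl[\sup_{\|w\|\le1}|S^\xi_t(w)-S^\xi_k(w)|\,;\,\tau_A>n\Bigr]\le C_A(1+|\theta|+|\xi|)\,e^{-c_1k}\,\Theta_k,
\]
where $\Theta_k:=\exp\{\frac12\theta^2\min(k+C_1,n)\}$. Moreover, $|S_0^\xi(w)|\le C\Theta_0\|w\|$.
\end{lemma}

\begin{proof}
Write $\Delta X$ and $\Delta L$ for the increments of $X(x)$ and $L(x)$ over $[t,n]$. Then
\[
|e^\xi_t(x)|=\exp\Bigl\{\gamma X_t(x)-\tfrac12\gamma^2t+\tfrac12\theta^2n-\tfrac12\Var(\theta\Delta X+\Delta L)\Bigr\}.
\]
By \eqref{kernel}, $|E\Delta X\Delta L|\le C|\xi|$. If $n-t\ge1$, strict positive definiteness of $\int_0^1\kk_v\,\dd v$ gives $\Var(\Delta L)\ge c|\xi|^2$. Hence, in all cases, $\Var(\theta\Delta X+\Delta L)\ge\theta^2(n-t-C)^+$. It follows that
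\begin{equation}\label{modulus}
|e^\xi_t(x)|\le\Theta_k\,e^{\gamma X_t(x)-\gamma^2t/2},\qquad t\le k+1.
\end{equation}
This gives the bound on $S_0^\xi$.

Before $\tau_A$ we have $X_t(x)\le2t+A$. Let $c_2:=\min\{1,(2-\max I)^2\}$. Then
\[
e^{-2t}E\bigl[e^{2\gamma X_t(x)-\gamma^2t};X_t(x)\le2t+A\bigr]\le C_Ae^{-c_2t}.
\]
For $\gamma\le1$ this follows by dropping the restriction. For $\gamma>1$, use $e^{2\gamma X_t}\le e^{(2\gamma-2)(2t+A)}e^{2X_t}$.

Since $\dd e_t^\xi=e_t^\xi(\zeta\,\dd X_t+i\,\dd L_t)$, the bracket bound from Step~1 of the proof of Proposition~\ref{key} applies. For deterministic $|w|\le1$ it gives
\[
E\bigl[|S^\xi_t(w)-S^\xi_k(w)|;\tau_A>n\bigr]\le C_A(1+|\theta|+|\xi|)\,e^{-c_2k/2}\,\Theta_k.
\]
Split $Q$ into at most $Ce^{c_2k/4}$ squares of side at most $e^{-c_2k/8}$, and apply this to the indicator of each. Now replace a function $w$ with $\|w\|\le1$ by a constant on each square. The error is at most $Ce^{-c_2k/16}N^{-2}\sum_x(|e^\xi_t(x)|+|e^\xi_k(x)|)$, which has mean at most $Ce^{-c_2k/16}\Theta_k$ by \eqref{modulus}. So $c_1:=c_2/16$ works.
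\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Let $\chi:=h^{D_N}/\sqrt g$ and
\begin{align*}
\wh f(x,\zeta,\xi)&:=(2\pi)^{-1-|\Lambda|}\int f(x,\sqrt g\,s,\sqrt g\,\phi)\,e^{-\zeta s-i\xi\cdot\phi}\,\dd s\,\dd\phi,\\
U_N(\zeta)&:=N^{-2}\sum_{x\in D_N}\int\wh f(x/N,\zeta,\xi)\,e^{\zeta\chi_x-\zeta^2n/2+i\sum_z\xi_z(\chi_x-\chi_{x+z})}\,\dd\xi.
\end{align*}
The function $U_N$ is entire. For $\gamma=2\lambda$ in the interior of $I$ and $a_N=\sqrt g\,\gamma n$, Fourier inversion gives
\begin{equation}\label{inversion}
\langle\eta_{N,a_N},f\rangle=\sqrt n\int_\R e^{-\theta^2n/2}\,U_N(\gamma+i\theta)\,\dd\theta.
\end{equation}

\emph{Step 1: Expansion.} By Lemma~\ref{couple}, $U_N(\zeta)=\int S_n^\xi(w_{\zeta,\xi})\,\dd\xi$, where
\[
w_{\zeta,\xi}(x):=\wh f(x,\zeta,\xi)\exp\Bigl\{\zeta\varphi_N(x)+i\sum_z\xi_z[\varphi_N(x)-\varphi_N(x+z/N)]\Bigr\}.
\]
As $f$ is smooth, on $\{\|\varphi_N\|\le A\}$ we have $\|w_{\zeta,\xi}\|\le C_{A,p}(1+|\theta|+|\xi|)^{-p}$ for every~$p$. Let $G_A:=\{\tau_A>n,\ \|\varphi_N\|\le A\}$. For large $A$, its probability is close to one uniformly in~$N$. By Lemma~\ref{complex},
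\[
E\bigl[|U_N(\gamma+i\theta)|;G_A\bigr]\le\frac{C_A}{1+\theta^2}\sum_{0\le k\le n}e^{-c_1k}\Theta_k.
\]
This is bounded for $\theta^2\le c_1$. By the mean value property, $U_N$ is therefore tight in the space of analytic functions on the rectangle $\{\gamma\in\operatorname{int}I,\ \theta^2<c_1\}$.

For $\theta^2\ge c_1/4$, the sum multiplied by $e^{-\theta^2n/2}$ is at most
\[
\sum_ke^{-c_1k-\frac18c_1(n-k-C_1)^+}\le Ce^{-c_1n/8}.
\]
Taylor expansion in \eqref{inversion} thus yields
\begin{equation}\label{expansion}
\langle\eta_{N,a_N},f\rangle=\sqrt{2\pi}\Bigl[U_N(\gamma)-\frac1{2n}U_N''(\gamma)\Bigr]+O_P(n^{-2}),
\end{equation}
where $O_P(\delta_N)$ denotes $\delta_N$ times a tight sequence.

By \eqref{expansion} and Lemma~\ref{fixed}, $\sqrt{2\pi}\,U_N(\gamma)\toP\langle Z_{\gamma/2}\otimes\pi_{\gamma/2},f\rangle$ for each $\gamma\in\operatorname{int}I$. By tightness and the identity theorem, $\sqrt{2\pi}\,U_N$ converges in probability, locally uniformly on the rectangle, to an analytic extension of this limit. This proves the analyticity claim, and shows that
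\begin{equation}\label{second}
\sqrt{2\pi}\,U_N''(2\lambda)\toP\tfrac14\,\partial_\lambda^2\langle Z_\lambda\otimes\pi_\lambda,f\rangle.
\end{equation}

\emph{Step 2: The leading term.} Now let $\zeta=\gamma=2\lambda$. By \eqref{kernel}, the characteristic function of $\phi/\sqrt g$ under $\nu_\lambda$ is $\wh\nu(\xi)=e^{i\gamma\cc_\infty-\vv_\infty/2}$. Put $w^0_\xi(x):=\wh f(x,\gamma,\xi)e^{\gamma\varphi_N(x)}$. Since $2\pi g=4$,
\[
\langle Z_{N,\lambda}\otimes\pi_\lambda,f\rangle=\sqrt{2\pi}\int\wh\nu(\xi)\,S_n^0(w_\xi^0)\,\dd\xi.
\]
Let $k:=\lfloor n/2\rfloor$. By Lemma~\ref{complex}, replacing $S_n$ by $S_k$, both here and in $U_N(\gamma)$, costs $O_P(N^{-c_1/2})$. Next,
\[
e_k^\xi(x)=e_k^0(x)\exp\bigl\{iL_k(x)+i\gamma(\cc_n-\cc_k)-\tfrac12(\vv_n-\vv_k)\bigr\}.
\]
By \eqref{kernel}, each of $\cc_k$, $\vv_k$, $\cc_n-\cc_\infty$ and $\vv_n-\vv_\infty$ is $O((1+|\xi|^2)/N)$. Under the tilt by $e_k^0(x)$, the variable $L_k(x)$ has mean $\gamma\cc_k$ and variance~$\vv_k$. Hence
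\[
E\bigl|e_k^\xi(x)-\wh\nu(\xi)e_k^0(x)\bigr|\le C(1+|\xi|^2)N^{-1/2}.
\]
On $G_A$ we also have $|w_{\gamma,\xi}-w^0_\xi|\le C_{A,p}(1+|\xi|)^{-p}N^{-1/2}$ for every~$p$. Altogether,
\[
\sqrt{2\pi}\,U_N(\gamma)=\langle Z_{N,\lambda}\otimes\pi_\lambda,f\rangle+O_P(N^{-c})
\]
for some $c>0$. Inserting this and \eqref{second} into \eqref{expansion} completes the proof.
\end{proof}

\end{document}
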